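\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\vvert}{|\!|\!|}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sd}{\operatorname{sd}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\begin{document}

\title{Measurable eigenvalues of minimal Cantor systems of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the measurable eigenvalues of every minimal Cantor system, for every ergodic measure, from the combinatorial data of a Bratteli-Vershik representation. This removes the finite rank hypothesis from the criteria of Durand, Frank and Maass. After a telescoping that depends neither on the local orders nor on the candidate eigenvalue, the condition is the convergence of one explicit series. In finite rank we give a second series, which needs no telescoping. The results also hold for non simple diagrams. As an application, we prove that the Pascal adic transformation is weakly mixing for each of its non atomic ergodic measures.
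\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of an ergodic system determine its Kronecker factor and decide whether it is weakly mixing. When the system is built from a sequence of Kakutani-Rohlin towers, one would like to read them from the rules of the construction. Every minimal Cantor system has such a description, in the form of an ordered Bratteli diagram \cite{HPS}.

This problem was solved for substitutions by Host \cite{Host}, for rank one transformations by Choksi and Nadkarni \cite{CN}, and for linearly recurrent systems in \cite{CDHM,BDM1}. A necessary condition in finite rank was found in \cite{BDM2}. The most general results are those of Durand, Frank and Maass \cite{DFM}. They describe the continuous eigenvalues of all minimal Cantor systems by the convergence of a series, and they give two criteria for measurable eigenvalues. The first is a uniform limit in two indices and requires a proper, clean diagram of finite rank. The second is a series, but it requires a stable diagram of exact finite rank, and its terms contain unknown auxiliary functions. Since then, Berth\'e, Cecchi Bernales and Yassawi \cite{BCY} have studied measurable eigenvalues of non proper finitary $S$-adic systems of exact finite rank. Berth\'e, Cecchi-Bernales and Espinoza \cite{BCE} have extended the continuous criterion to all primitive recognizable $S$-adic representations, leaving the measurable case aside. To our knowledge, the two measurable criteria of \cite{DFM} have not been superseded.

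In this article we remove these restrictions; continuous eigenvalues are not considered. Theorem \ref{theo:dichotomy} extends the first criterion to every diagram, of any rank, and sharpens it to a zero-one law. Our main result, Theorem \ref{theo:series}, says that $\lambda$ is an eigenvalue if and only if an explicit series converges, each term being read from two consecutive levels of the diagram. It involves no auxiliary function and no bound on the rank. Its only hypothesis can always be obtained by a telescoping that depends on the incidence matrices and the measure alone. For diagrams of finite rank, Theorem \ref{theo:loops} gives a series criterion with no further hypothesis.

We then show that in Theorem \ref{theo:series} one level is not enough and the hypothesis cannot be dropped. Finally we treat the Pascal adic transformation, whose diagram has infinite rank. Its weak mixing is a long standing question \cite{PS,AP,MP,JRV}. Vershik \cite{Ver} sketched an argument by a different method, but we know of no complete proof, and we give one in Theorem \ref{theo:pascal}. The necessary condition from which it starts was already known \cite{PS,AP}. The new part is the proof that only $\lambda=1$ satisfies it.

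The article is organized as follows. Section \ref{sec:def} fixes the notation. Section \ref{sec:general} deals with arbitrary rank and Section \ref{sec:finite} with finite rank. The examples and the Pascal adic transformation are in Section \ref{sec:examples}.

\section{Definitions and notation}\label{sec:def}

We follow the notation of \cite{DFM} where possible. We write $\TT$ for the unit circle, $\vvert\cdot\vvert$ for the distance to $\ZZ$, and $\lambda=\exp(2i\pi\alpha)$ with $\alpha\in\RR$.

\subsection{Bratteli-Vershik systems}
An ordered Bratteli diagram has finite vertex sets $V_0=\{v_0\},V_1,\dots$, finite sets $E_n$ of edges from $V_{n-1}$ to $V_n$, and a linear order on the edges entering each vertex. Let $E_{m,n}$ be the set of paths from $V_m$ to $V_n$. Let $E_{m,n}(u,v)$ consist of those from $u$ to $v$, and let $P_{m,n}(u,v)$ be their number. The incidence matrices are $M_{n+1}=P_{n,n+1}$ and the heights are $h_n(v)=P_{0,n}(v_0,v)$, with $h_0(v_0)=1$. The diagram has \emph{finite rank} if $\#V_n$ is bounded.

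Two paths of $E_{m,n}$ with the same end are compared at the last edge where they differ. The \emph{suffix vector} $s(e)\in\NN^{V_m}$ of $e\in E_{m,n}$ counts the paths strictly larger than $e$ according to their source. We put $\sigma(e)=\langle s(e),h_m\rangle$.

Let $X$ be the space of infinite paths $x=(x_1,x_2,\dots)$ from $v_0$, and let $\tau_n(x)\in V_n$ be the vertex of $x$ at level $n$. The Vershik map $T$ replaces the shortest non maximal initial segment of $x$ by its successor. Let $B_n(v)$ be the cylinder of the maximal path from $v_0$ to $v\in V_n$. The entrance time of $x$ to $B_n(\tau_n(x))$ is $r_n(x)=\sigma(x_1,\dots,x_n)$, with $r_0=0$. We have
\begin{gather}
r_n(x)-r_m(x)=\sigma(x_{m+1},\dots,x_n),\label{eq:r}\\
\tau_n(Tx)=\tau_n(x)\quad\text{and}\quad r_n(Tx)=r_n(x)-1\qquad\text{if }r_n(x)>0.\label{eq:T}
\end{gather}

\subsection{Invariant measures}
We call $(X,T,\mu)$ an \emph{ergodic Bratteli-Vershik system} if $\mu$ is a probability measure on $X$ such that:
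\begin{itemize}
\item the cylinder of a path from $v_0$ to $v\in V_n$ has a measure $\mu_n(v)>0$ depending only on $v$;
\item the maximal and the minimal infinite paths form a null set, so that $T$ is an automorphism of $(X,\mu)$;
\item $T$ is ergodic.
\end{itemize}
Any Bratteli-Vershik representation of a minimal Cantor system, with any ergodic measure, is of this kind. We do not assume the diagram to be simple or properly ordered. Set
\begin{align*}
\pi_n(u)&=\mu(\tau_n=u)=h_n(u)\mu_n(u),\\
\pi_n(u,v)&=\mu(\tau_n=u,\tau_{n+1}=v)=h_n(u)M_{n+1}(u,v)\mu_{n+1}(v).
\end{align*}
A given path of $E_{m,n}(u,v)$ is followed with probability $h_m(u)\mu_n(v)$. Let $\T_n$ and $\F_n$ be the $\sigma$-algebras generated by $(x_1,\dots,x_n)$ and by $(x_{n+1},x_{n+2},\dots)$. Given $\tau_n$, the path $(x_1,\dots,x_n)$ is uniformly distributed and independent of $\F_n$. We call this the \emph{Markov property}. For $g\in L^2(\mu)$ we write $\sd(g)=\|g-\EE g\|_2$.

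\subsection{Eigenfunctions}
The number $\lambda$ is an \emph{eigenvalue} if $f\circ T=\lambda f$ for some non zero $f\in L^2(\mu)$. By ergodicity $f$ is unique up to a scalar, and we always take $|f|=1$. The function $\lambda^{r_n}f$ is $\F_n$-measurable. Hence, as in \cite{BDM1,DFM},
\begin{equation}\label{eq:fn}
f_n:=\EE(f|\T_n)=\lambda^{-r_n}c_n(\tau_n)z_n(\tau_n),\qquad
c_n(u)z_n(u)=\frac1{\mu_n(u)}\int_{B_n(u)}f\,d\mu,
\end{equation}
with $c_n(u)\in[0,1]$ and $z_n(u)\in\TT$. By the martingale theorem, $f_n\to f$ and $c_n(\tau_n)\to1$ almost everywhere, and $\sum_n\|f_{n+1}-f_n\|_2^2\le1$.

\subsection{Twisted matrices and defects}
For $m<n$, $u\in V_m$ and $v\in V_n$, put
$$W_{m,n}(u,v)=\sum_{e\in E_{m,n}(u,v)}\lambda^{\sigma(e)}.$$
These are the exponential sums of \cite{DFM}. Up to conventions, they form the spectral cocycle of \cite{BS}. Define the \emph{defects}
\begin{align*}
\delta_{m,n}(u)&=\sum_{v\in V_n}\frac{\mu_n(v)}{\mu_m(u)}\big(P_{m,n}(u,v)-|W_{m,n}(u,v)|\big),\\
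\Delta_{m,n}&=\EE\,\delta_{m,n}(\tau_m)=1-\sum_{u,v}h_m(u)\mu_n(v)|W_{m,n}(u,v)|.
\end{align*}
They lie in $[0,1]$, since $\mu_m=P_{m,n}\mu_n$. Expanding the square and using \eqref{eq:r} gives
\begin{equation}\label{eq:min}
2\Delta_{m,n}=\min_{\phi:V_m\times V_n\to\TT}\big\|\lambda^{r_n-r_m}-\phi(\tau_m,\tau_n)\big\|_2^2 .
\end{equation}

\section{Measurable eigenvalues in arbitrary rank}\label{sec:general}

We first recall the results to be extended. In a \emph{clean} diagram of finite rank all the $V_n$, $n\geq 1$, are identified. There are then a set of vertices $I_\mu$ and $\delta_0>0$ such that $\pi_n(v)\ge\delta_0$ for $v\in I_\mu$, while $\pi_n(v)\to0$ for $v\notin I_\mu$. The rank is \emph{exact} if $I_\mu$ contains every vertex. The diagram is \emph{stable} if $h_m(u)P_{m,n}(u,v)>\delta_0h_n(v)/2$ for all $1\le m<n$ and $u,v\in I_\mu$.

\begin{theo}[{\cite[Theorems 10 and 17]{DFM}}]\label{theo:old}
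Consider a minimal Cantor system with a proper and clean representation of finite rank, in the sense of \cite{DFM}, and an ergodic measure $\mu$.
\begin{enumerate}
\item $\lambda$ is an eigenvalue if and only if, for all $u$ and all $v\in I_\mu$,
$$\frac{h_m(u)}{h_n(v)}\big(P_{m,n}(u,v)-|W_{m,n}(u,v)|\big)\xrightarrow[m\to\infty]{}0\quad\text{uniformly for }n>m.$$
\item If the diagram is also stable and of exact rank, $\lambda$ is an eigenvalue if and only if there are functions $\rho_n:V_n\to\RR$ such that
$$\sum_{n\ge1}\sum_{u,v}\frac1{M_{n+1}(u,v)}\sum_{e\in E_{n,n+1}(u,v)}\big|\lambda^{\sigma(e)+\rho_n(u)-\rho_{n+1}(v)}-1\big|^2<\infty.$$
\end{enumerate}
\end{theo}

\subsection{A zero-one law}

\begin{theo}\label{theo:dichotomy}
Let $(X,T,\mu)$ be an ergodic Bratteli-Vershik system. For all $m$ and $u\in V_m$, the sequence $(\delta_{m,n}(u);n>m)$ is non decreasing. Its limit is $1-c_m(u)$ if $\lambda$ is an eigenvalue, and $1$ otherwise. Consequently, the following are equivalent:
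\begin{enumerate}
\item $\lambda$ is an eigenvalue;
\item $\sup_{n>m}\delta_{m,n}(\tau_m)\to0$ almost everywhere as $m\to\infty$;
\item $\sup_{n>m}\Delta_{m,n}\to0$ as $m\to\infty$;
\item $\sup_{n>m}\Delta_{m,n}<1$ for some $m$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\mathcal H_n$ be the space of $g\in L^2(\mu)$ such that $\lambda^{r_n}g$ is $\F_n$-measurable. Equivalently, $g\circ T=\lambda g$ almost everywhere on $\{r_n>0\}$. These sets increase to a set of full measure, so the spaces $\mathcal H_n$ decrease to $\mathcal H=\{g;\,g\circ T=\lambda g\}$. The orthogonal projection onto $\mathcal H_n$ is
$$\Pi_ng=\lambda^{-r_n}\EE(\lambda^{r_n}g|\F_n),$$
and it converges strongly to the projection $\Pi$ onto $\mathcal H$.

Take $g=\mathbf 1_{B_m(u)}$. Since $r_m=0$ on $B_m(u)$, we get $\Pi_ng=\lambda^{-r_n}W_{m,n}(u,\tau_n)/h_n(\tau_n)$. Thus
$$\|\Pi_ng\|_1=\sum_v\mu_n(v)|W_{m,n}(u,v)|=\mu_m(u)\big(1-\delta_{m,n}(u)\big).$$
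This is non increasing in $n$, because $\Pi_{n+1}=\Pi_{n+1}\Pi_n$ and $\Pi_{n+1}$ does not increase the $L^1$ norm. The limit is $\|\Pi g\|_1$. It is $0$ if $\mathcal H=\{0\}$, and it is $|\int_{B_m(u)}f\,d\mu|=\mu_m(u)c_m(u)$ otherwise. This proves the first assertion, and with it (1)$\Rightarrow$(2) and (4)$\Rightarrow$(1). Dominated convergence gives (2)$\Rightarrow$(3), and (3)$\Rightarrow$(4) is clear.
\end{proof}

Note that $\Delta_{m,n}$ is the sum of the quantities in Theorem \ref{theo:old}(1) over all $u$ and $v$, with weights $\pi_n(v)$. In a clean diagram the vertices $v\notin I_\mu$ contribute at most $\mu(\tau_n\notin I_\mu)$, which tends to $0$. So Theorem \ref{theo:old}(1) is a special case of (1)$\Leftrightarrow$(3).

\subsection{A necessary and sufficient condition given by a series}
We say that the system is \emph{weakly stable} if, for some $\kappa\in(0,1)$, the numbers
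$$\varepsilon_n=\sum_{u\in V_n}\sum_{v\in V_{n+1}}\max\big(0,\ \kappa\,\pi_n(u)\pi_{n+1}(v)-\pi_n(u,v)\big)$$
are summable. This involves neither the local orders nor $\lambda$. A stable diagram of exact rank satisfies it with $\kappa=\delta_0/2$ and $\varepsilon_n=0$.

\begin{lemma}\label{lem:telescope}
Every ergodic Bratteli-Vershik system becomes weakly stable after a telescoping that depends only on the incidence matrices and on $\mu$.
\end{lemma}

\begin{proof}
Take $\lambda=1$ in the previous proof. It shows that $\mu(\tau_m=u|\tau_n)=\Pi_n\mathbf 1_{\{\tau_m=u\}}$ tends to $\pi_m(u)$ in $L^1$. Since $V_m$ is finite,
$$\sum_{u,v}\big|h_m(u)P_{m,n}(u,v)\mu_n(v)-\pi_m(u)\pi_n(v)\big|\xrightarrow[n\to\infty]{}0.$$
Keep only levels $0=n_0<n_1<\cdots$ such that this sum is at most $2^{-k}$ for $(m,n)=(n_k,n_{k+1})$.
\end{proof}

The next theorem therefore applies to every minimal Cantor system and every ergodic measure. Write $\omega_n=\lambda^{r_{n+1}-r_n}$, which is a function of the edge $x_{n+1}$.

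\begin{theo}\label{theo:series}
Let $(X,T,\mu)$ be a weakly stable ergodic Bratteli-Vershik system, of finite or infinite rank. The following are equivalent:
\begin{enumerate}
\item $\lambda$ is an eigenvalue;
\item $\sum_n\Delta_{n,n+2}<\infty$, that is,
$$\sum_{n\ge1}\ \sum_{u\in V_n}\sum_{v\in V_{n+2}}h_n(u)\mu_{n+2}(v)\bigg(P_{n,n+2}(u,v)-\Big|\sum_{e\in E_{n,n+2}(u,v)}\lambda^{\langle s(e),h_n\rangle}\Big|\bigg)<\infty;$$
\item there are functions $z_n:V_n\to\TT$ with $\sum_n\|\omega_nz_n(\tau_n)-z_{n+1}(\tau_{n+1})\|_2^2<\infty$.
\end{enumerate}
\end{theo}

In a stable diagram of exact rank, the probability of an edge from $u$ to $v$ is comparable to $1/M_{n+1}(u,v)$. So Theorem \ref{theo:old}(2) is a special case of (1)$\Leftrightarrow$(3). We prove a preliminary lemma and then divide the proof into three parts. Put $\zeta=\sqrt{1-\kappa}$.

\begin{lemma}\label{lem:tools}
Let $\Phi$ denote a function with values in $[0,4]$.
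\begin{enumerate}
\item[(a)] $\kappa\sum_{u,v}\pi_n(u)\pi_{n+1}(v)\Phi(u,v)\le\EE\,\Phi(\tau_n,\tau_{n+1})+4\varepsilon_n$.
\item[(b)] For a function of three vertices,
$$\kappa^2\sum_{u,v,w}\pi_n(u)\pi_{n+1}(v)\pi_{n+2}(w)\Phi(u,v,w)\le\EE\,\Phi(\tau_n,\tau_{n+1},\tau_{n+2})+4\varepsilon_n+4\varepsilon_{n+1}.$$
\item[(c)] If $G$ is a function of $\tau_{n+1}$ and $|G|\le1$, then $\sd(\EE(G|\T_n))\le\zeta\sd(G)+2\sqrt{\varepsilon_n}$.
\item[(d)] If $(y_n;n\ge m)$ is bounded and $0\le y_n\le\zeta y_{n+1}+b_n$ with $b_n\geq0$, then $\|y\|_{\ell^2}\le\|b\|_{\ell^2}/(1-\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition of $\varepsilon_n$. For (b), apply (a) at level $n$ to $\sum_w\pi_{n+2}(w)\Phi(u,v,w)$, and then at level $n+1$ to $\sum_u\pi_n(u,v)\Phi(u,v,w)/\pi_{n+1}(v)$. By the Markov property, the expectation of the last function is $\EE\,\Phi(\tau_n,\tau_{n+1},\tau_{n+2})$.

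For (c), write $G=g(\tau_{n+1})$ and $\EE(G|\T_n)=g'(\tau_n)$. For each $u$ we have $\sum_v\pi_{n+1}(v)|g(v)-g'(u)|^2\ge\sd(G)^2$. So by (a),
$$\sd(G)^2-\sd(\EE(G|\T_n))^2=\EE|g(\tau_{n+1})-g'(\tau_n)|^2\ge\kappa\sd(G)^2-4\varepsilon_n.$$
For (d), iteration gives $y_n\le\sum_{k\ge0}\zeta^kb_{n+k}$, and we apply the triangle inequality in $\ell^2$.
\end{proof}

\subsubsection{Proof that (2) and (3) are equivalent}
Assume (3). Taking $\phi(u,v)=\overline{z_n(u)}z_{n+2}(v)$ in \eqref{eq:min} bounds $(2\Delta_{n,n+2})^{1/2}$ by the sum of two consecutive norms in (3). This gives (2).

The converse is analogous to the reduction lemma of Dolgopyat and Sarig for uniformly elliptic Markov chains \cite{DS}. Assume (2), and let $\phi_n$ realize the minimum in \eqref{eq:min} for the levels $n$ and $n+2$. For $v\in V_{n+1}$ and $w\in V_{n+2}$ put
$$\Phi(v,w)=\min_{t\in\TT}\EE\big(|\omega_n-t\phi_n(\tau_n,w)|^2\ \big|\ \tau_{n+1}=v\big).$$
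Condition on the edge $x_{n+2}$ and take $t=\overline{\omega_{n+1}}$. The Markov property gives $\EE\,\Phi(\tau_{n+1},\tau_{n+2})\le2\Delta_{n,n+2}$. By Lemma \ref{lem:tools}(a), some $w_0$ satisfies
$$\EE\,\Phi(\tau_{n+1},w_0)\le(2\Delta_{n,n+2}+4\varepsilon_{n+1})/\kappa.$$
Let $a_n=\phi_n(\cdot,w_0)$, and let $b_n(v)$ be a value of $t$ realizing $\Phi(v,w_0)$. Then
\begin{equation}\label{eq:ab}
\sum_n\|\omega_n-a_n(\tau_n)b_n(\tau_{n+1})\|_2^2<\infty.
\end{equation}
Now let $\Psi_n(u,v,w)=|a_n(u)b_n(v)a_{n+1}(v)b_{n+1}(w)-\phi_n(u,w)|^2$. By (2), \eqref{eq:ab} and the triangle inequality, $\sum_n\EE\,\Psi_n(\tau_n,\tau_{n+1},\tau_{n+2})<\infty$. By Lemma \ref{lem:tools}(b) there are vertices $u_n$ and $w_n$ with $\sum_n\EE\,\Psi_n(u_n,\tau_{n+1},w_n)<\infty$. Hence there are constants $t_n\in\TT$ such that
$$\sum_n\|b_n(\tau_{n+1})a_{n+1}(\tau_{n+1})-t_n\|_2^2<\infty.$$
Together with \eqref{eq:ab}, this gives (3) for $z_n=t_1\cdots t_{n-1}\overline{a_n}$.

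\subsubsection{Proof of the necessity of the conditions}
Let $f$ be an eigenfunction. We prove (3) for the functions $z_n$ of \eqref{eq:fn}. Put $F_n=\lambda^{-r_n}z_n(\tau_n)$. Then $f_n=|f_n|F_n$, and the $n$-th norm in (3) is $\|F_{n+1}-F_n\|_2$.

The functions $|f_n|=c_n(\tau_n)$ form a submartingale, and their means $\bar c_n$ increase to $1$. The function $\EE(|f_{n+1}|\,|\,\T_n)-|f_n|$ takes values in $[0,1]$ and has mean $\bar c_{n+1}-\bar c_n$. Its $L^2$ norm is thus at most $(\bar c_{n+1}-\bar c_n)^{1/2}$. By Lemma \ref{lem:tools}(c),
$$\sd(|f_n|)\le\zeta\sd(|f_{n+1}|)+2\sqrt{\varepsilon_n}+(\bar c_{n+1}-\bar c_n)^{1/2}.$$
So $\sum_n\sd(|f_n|)^2<\infty$ by Lemma \ref{lem:tools}(d). Since $\|f_n-\bar c_nF_n\|_2=\sd(|f_n|)$, we have
$$\bar c_n\|F_{n+1}-F_n\|_2\le\|f_{n+1}-f_n\|_2+\sd(|f_n|)+\sd(|f_{n+1}|)+(\bar c_{n+1}-\bar c_n).$$
Each term on the right is square summable, and (3) follows.

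\subsubsection{Proof of the sufficiency of the conditions}
Assume (3). Put $\xi_n=\omega_nz_n(\tau_n)\overline{z_{n+1}(\tau_{n+1})}$ and $e_n=\|\xi_n-1\|_2$. Multiplying the $z_n$ successively by constants of modulus one, we can arrange that $\EE\xi_n\ge0$ for all $n$. This does not increase $e_n^2=2-2\operatorname{Re}\EE\xi_n$. So $\sum e_n^2<\infty$ and $1-\EE\xi_n=e_n^2/2$.

Fix $m<N$. Let $G_n=\EE(\xi_n\cdots\xi_{N-1}|\T_n)$ for $m\le n<N$, and $G_n=1$ for $n\ge N$. By the Markov property $G_n$ is a function of $\tau_n$. Moreover $|G_n|\le1$, and $G_n=\EE(\xi_nG_{n+1}|\T_n)$ for $n<N$. Therefore
\begin{align*}
\sd(G_n)&\le\zeta\sd(G_{n+1})+2\sqrt{\varepsilon_n}+e_n,\\
|\EE G_n-\EE G_{n+1}|&\le|\EE((\xi_n-1)G_{n+1})|\le e_n^2/2+e_n\sd(G_{n+1}).
\end{align*}
Sum the second inequality over $n\ge m$. Using the Cauchy-Schwarz inequality, the first inequality and Lemma \ref{lem:tools}(d), we obtain
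$$|\EE G_m-1|\le\frac{2}{1-\zeta}\sum_{n\ge m}(2\sqrt{\varepsilon_n}+e_n)^2 .$$
For $m$ large this is at most $1/2$, whatever $N$ is. Then
$$1-\Delta_{m,N}\ge\big|\EE\big(\lambda^{r_N-r_m}z_m(\tau_m)\overline{z_N(\tau_N)}\big)\big|=|\EE G_m|\ge1/2$$
for all $N>m$. By condition (4) of Theorem \ref{theo:dichotomy}, $\lambda$ is an eigenvalue. \qed

\medskip
Under a lower bound that holds for all stable diagrams of exact rank, the measure disappears from the criterion.

\begin{coro}
Suppose that $h_n(u)M_{n+1}(u,v)\ge\kappa h_{n+1}(v)$ for some $\kappa\in(0,1)$ and all $n,u,v$. Then $\lambda$ is an eigenvalue if and only if
$$\sum_{n\ge1}\sum_{u,v}\Big(1-\frac{|W_{n,n+2}(u,v)|}{P_{n,n+2}(u,v)}\Big)<\infty.$$
\end{coro}

\begin{proof}
We have $\pi_n(u,v)\ge\kappa\pi_{n+1}(v)$. Hence $\varepsilon_n=0$, $\pi_n(u)\ge\kappa$, and $\kappa^2\le h_n(u)P_{n,n+2}(u,v)\mu_{n+2}(v)\le1$. Apply Theorem \ref{theo:series}.
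\end{proof}

\section{Measurable eigenvalues in finite rank without telescoping}\label{sec:finite}

Fix $\delta_0\in(0,1]$ and call $v\in V_n$ \emph{heavy} if $\pi_n(v)\ge\delta_0$. If $\#V_n\le d$ for infinitely many $n$, then $\delta_0=1/d$ yields infinitely many heavy vertices. A \emph{loop} is a pair $(e,e')$ of paths in the same set $E_{m,n}(u,v)$, where $u$ and $v$ are heavy, such that $e$ and $e'$ share no heavy vertex other than $u$ and $v$. Its \emph{weight} is $\mathsf w(e,e')=(h_m(u)\mu_n(v))^2$.

\begin{theo}\label{theo:loops}
Let $(X,T,\mu)$ be an ergodic Bratteli-Vershik system with infinitely many heavy vertices, for instance any system of rank $d$ with $\delta_0=1/d$. Then $\lambda=\exp(2i\pi\alpha)$ is an eigenvalue if and only if
\begin{equation}\label{eq:loops}
\sum_{\text{loops }(e,e')}\mathsf w(e,e')\,\vvert\alpha(\sigma(e)-\sigma(e'))\vvert^2<\infty.
\end{equation}
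\end{theo}

The proof uses two independent paths. It combines symmetrization with the exchange of paths at their meeting points, a device that goes back to Karlin and McGregor \cite{KM}.

Let $\mathbb P=\mu\times\mu$. Call $n$ a \emph{meeting level} of $(x,y)\in X^2$ if $\tau_n(x)=\tau_n(y)$ and this vertex is heavy. For infinitely many $n$ this has probability at least $\delta_0^2$. So the set of pairs with infinitely many meeting levels has positive measure. It is invariant under $T\times\mathrm{Id}$ and $\mathrm{Id}\times T$, hence it has full measure. Let $0=t_0<t_1<\cdots$ be the meeting levels and put
$$k_j=(r_{t_j}-r_{t_{j-1}})(y)-(r_{t_j}-r_{t_{j-1}})(x),\qquad Z_m=\sum_{j;\ t_{j-1}\ge m}\vvert\alpha k_j\vvert^2.$$
The weight of a loop is the probability that $(x,y)$ follows it. So the series \eqref{eq:loops} equals $\int Z_0\,d\mathbb P$.

\begin{lemma}\label{lem:swap}
Let $\Omega$ be the set of pairs for which $\lambda^{r_{t_j}(y)-r_{t_j}(x)}=\lambda^{k_1+\dots+k_j}$ converges as $j\to\infty$. Then $\mathbb P(\Omega)=\mathbb P(Z_0<\infty)$.
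\end{lemma}

\begin{proof}
For a sequence of signs $\epsilon=(\epsilon_j)$, let $\Theta_\epsilon$ exchange the portions of $x$ and $y$ between levels $t_{j-1}$ and $t_j$ whenever $\epsilon_j=-1$. This map keeps the meeting levels and changes $k_j$ into $\epsilon_jk_j$. Whether the $n$-th edges are exchanged is decided by the preceding edges. So $\Theta_\epsilon$ induces an involution of $E_{0,n}\times E_{0,n}$, which preserves the unordered pair of end vertices. Hence $\Theta_\epsilon$ preserves $\mathbb P$.

Let $\theta_j\in(-1/2,1/2]$ be congruent to $\alpha k_j$ modulo $1$. Then $\Theta_\epsilon(x,y)\in\Omega$ if and only if $\sum\epsilon_j\theta_j$ converges modulo $1$. This forces $\theta_j\to0$, so it is equivalent to convergence in $\RR$. For independent fair signs, the Khintchine-Kolmogorov theorem says that such convergence has probability $1$ if $\sum\theta_j^2<\infty$, and probability $0$ otherwise. We conclude by Fubini's theorem.
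\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:loops}]
Assume \eqref{eq:loops}. By Lemma \ref{lem:swap}, $F(x,y)=\lim_j\lambda^{r_{t_j}(y)-r_{t_j}(x)}$ exists almost everywhere. By \eqref{eq:T}, $F(Tx,y)=\lambda F(x,y)$. So $F(\cdot,y)$ is an eigenfunction for almost every $y$.

Conversely, let $f$ be an eigenfunction. At a meeting level $n$, \eqref{eq:fn} gives
$$f_n(x)\overline{f_n(y)}=c_n(\tau_n(x))^2\lambda^{r_n(y)-r_n(x)}.$$
Hence $\mathbb P(\Omega)=1$, so $Z_0<\infty$ and $Z_m\to0$ almost everywhere. Choose $m_0$ such that $\mathbb P(Z_m>1)\le\delta_0^2/2$ for all $m\ge m_0$. For such $m$ and every heavy $v\in V_m$,
$$\mathbb P\big(Z_m>1\ \big|\ \tau_m(x)=\tau_m(y)=v\big)\le1/2.$$
Let $i\ge0$. On $\{Z_{m_0}>2i\}$, let $t$ be the first meeting level at which the partial sum of $Z_{m_0}$ exceeds $2i$. That partial sum is at most $2i+1$, so $Z_{m_0}>2i+2$ implies $Z_t>1$. The Markov property at the stopping time $t$ gives
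$$\mathbb P(Z_{m_0}>2i+2)\le\tfrac12\,\mathbb P(Z_{m_0}>2i).$$
Thus $Z_{m_0}$ is integrable, and so is $Z_0\le m_0+Z_{m_0}$.
\end{proof}

\section{Examples and Applications}\label{sec:examples}

\subsection{Sharpness of Theorem \ref{theo:series}}
Let $V_n=\{1,2\}$ for $n\geq 1$ and $h_1=(1,1)$. At each later level, let the sources of the edges entering $1$ and $2$ be, in order, $212$ and $21212$. This is a stationary representation of a minimal Cantor system. By the Perron-Frobenius theorem, $\pi_n(u,v)$ and $h_n(u)\mu_{n+2}(v)$ are bounded below. In particular the system is weakly stable. All heights are odd, so for $\lambda=-1$ an edge with source $u$ has $\lambda^{\sigma(e)}=(-1)^u$. Hence $\Delta_{n,n+1}=0$ for all $n\geq1$. On the other hand,
$$W_{n,n+2}=\begin{pmatrix}-3&-4\\4&5\end{pmatrix},\qquad P_{n,n+2}=\begin{pmatrix}5&8\\8&13\end{pmatrix}.$$
So $\Delta_{n,n+2}$ is bounded below and $-1$ is not an eigenvalue. Thus $\Delta_{n,n+2}$ cannot be replaced by $\Delta_{n,n+1}$.

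Now insert $k$ levels with identity incidence matrix after the $k$-th level, for every $k$. The system is unchanged. But for each fixed $l$ the new diagram has $\Delta_{n,n+l}=0$ for all large $n$. So weak stability cannot be omitted, even if two levels are replaced by any fixed number. Theorem \ref{theo:loops} still applies to this diagram.

\subsection{The Pascal adic transformation is weakly mixing}
The vertices of the Pascal diagram are the pairs $z=(a,b)$ of non negative integers, and the level of $z$ is $|z|=a+b$. The edges entering $(a,b)$ come from $(a,b-1)$ and $(a-1,b)$, in this order, when these are vertices. The height of $(a,b)$ is $C(a,b)=\binom{a+b}{a}$, and we put $C=0$ at the other points of $\ZZ^2$.

Fix $0<p<1$, let $q=1-p$, and set $\mu_{a+b}(a,b)=p^aq^b$. Then $(\tau_n)$ is the random walk with steps $(1,0)$ and $(0,1)$, taken with probabilities $p$ and $q$. This is an ergodic Bratteli-Vershik system, and all non atomic ergodic measures arise in this way (see \cite{PS,MP}).

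\begin{theo}\label{theo:pascal}
Let $0<p<1$. If $\vvert\alpha C(\tau_n)\vvert\to0$ almost surely, then $\alpha\in\ZZ$. Consequently, the Pascal adic transformation is weakly mixing for $\mu$.
\end{theo}

The second assertion follows from the first. Indeed, on the two paths from $(a,b)$ to $(a+1,b+1)$ the values of $\sigma$ are $C(a,b+1)$ and $C(a-1,b+1)$, which differ by $C(a,b)$. Hence
$$\delta_{m,m+2}(z)=pq\big(2-|1+\lambda^{C(z)}|\big).$$
If $\lambda$ is an eigenvalue, condition (2) of Theorem \ref{theo:dichotomy} gives $\lambda^{C(\tau_m)}\to1$ almost surely. This is the condition of \cite{PS,AP}.

The first assertion is proved in three steps. We show that if $\alpha C$ is close to $\ZZ$ on a large square, then near its centre the nearest integers are exactly proportional to $C$. Going back from such a square, we find a row where $\alpha C$ is far from $\ZZ$ at a positive proportion of the points. Finally, the walk must visit such squares, while it cannot cross such rows.

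\subsubsection{Solutions of Pascal's rule}
For functions on subsets of $\ZZ^2$ define
$$S_1\phi(a,b)=\phi(a-1,b),\qquad S_2\phi(a,b)=\phi(a,b-1),$$
$$\Lambda\phi(a,b)=b\,\phi(a-1,b)-a\,\phi(a,b-1).$$
\emph{Pascal's rule} is the equation $\phi=(S_1+S_2)\phi$. Up to signs it is the triangle equation of Dynnikov and Novikov \cite{DN}, and we are guided by their analogy between its solutions and holomorphic functions. The operator $\Lambda$ commutes with $S_1+S_2$, as both products equal $bS_1^2+(b-a)S_1S_2-aS_2^2$. At points with $a,b\ge1$, the function $C$ satisfies Pascal's rule and $\Lambda C=0$.

Let $\Q_d$ be the space of functions $\ZZ^2\to\mathbb C$ that satisfy Pascal's rule everywhere and agree with a polynomial of degree at most $d$ on each coset of $6\ZZ^2$. By the \emph{coefficients} of such a function we mean those of its $36$ polynomials.

\begin{lemma}\label{lem:poly}
Every $\phi\in\Q_8$ is uniquely written as $\phi=\phi_0+\Lambda\phi_1$ with $\phi_0\in\Q_0$ and $\phi_1\in\Q_7$. There is an integer $D\geq1$ such that $D\phi_0$ and $D\phi_1$ are integer valued whenever $\phi$ is.
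\end{lemma}

\begin{proof}
An element of $\Q_d$ is uniquely a sum $\sum_\chi\chi P_\chi$, where $\chi$ runs over the characters of $\ZZ^2/6\ZZ^2$ and the $P_\chi$ are polynomials of degree at most $d$. If $S_i\chi=\zeta_i\chi$, Pascal's rule reads $P_\chi=\zeta_1S_1P_\chi+\zeta_2S_2P_\chi$. Suppose $P_\chi\ne0$ has degree $k$ and leading form $P^*$. The terms of degree $k$ give $\zeta_1+\zeta_2=1$. Those of degree $k-1$ then give $(\zeta_1\partial_a+\zeta_2\partial_b)P^*=0$. So $P^*$ is a multiple of $(\zeta_1b-\zeta_2a)^k$.

Conversely, if $\zeta_1+\zeta_2=1$, then $\Lambda^k\chi$ lies in $\Q_k$ and is $\chi$ times a polynomial with leading form $(\zeta_1b-\zeta_2a)^k$. By induction on the degree, these functions, for $0\le k\le d$, form a basis of $\Q_d$. Thus $(\phi_0,\phi_1)\mapsto\phi_0+\Lambda\phi_1$ is an isomorphism from $\Q_0\oplus\Q_7$ onto $\Q_8$. In terms of coefficients, these spaces and this map are defined over $\QQ$, hence so is its inverse. By Lagrange interpolation, the coefficients of the integer valued elements of $\Q_8$ are rational with a common denominator. This gives $D$.
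\end{proof}

\subsubsection{Rigidity on large squares}
From now on assume that $\alpha\notin\ZZ$, and put
$$\varepsilon=\min\big(2^{-13},\ 1/(2D),\ \vvert\alpha\vvert/2\big).$$
Call a vertex $y$ \emph{bad} if $\vvert\alpha C(y)\vvert>\varepsilon$. The vertices on the axes are bad. Let $n$ be a large integer, and set $R=\lfloor n^{1/4}\rfloor$ and $H=\lceil n^{1/5}\rceil$. Write $Q(z,t)=\{y\in\ZZ^2;\|y-z\|_\infty\le t\}$. Call a vertex $z$ \emph{clear} if $n\le|z|\le2n$ and $Q(z,30R)$ contains no bad vertex. This square then lies in $\{a,b\ge1\}$. In the next lemma the implied constants are absolute.

\begin{lemma}\label{lem:rigid}
If $n$ is large enough and $z$ is clear, there is $\beta\in\RR$ such that $\beta C$ is integer valued on $Q(z,R)$ and $|\alpha-\beta|\,C(z)\le\varepsilon$.
\end{lemma}

\begin{proof}
On $Q(z,30R)$ write $\alpha C=\nu+\eta$, with $\nu$ integer valued and $|\eta|\le\varepsilon$. On $Q(z,29R)$ the function $(1-S_1-S_2)\eta$ is integer valued and bounded by $3\varepsilon<1$. So $\eta$ satisfies Pascal's rule there. On the same square the function
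$$w=\Lambda\eta=-\Lambda\nu$$
is integer valued, and $|w|\le n$. By commutation, it satisfies Pascal's rule on $Q(z,28R)$.

\smallskip\noindent{\it 1. The function $w$ is locally in $\Q_8$.}
Put $U_i=-S_i^3$ and $K=\frac13(S_1S_2)^{-1}(1+U_1+U_2)$. The identity
$$1-S_1^3-S_2^3-3S_1S_2=(1+S_1+S_2+S_1^2+S_2^2-S_1S_2)(1-S_1-S_2)$$
shows that $w=Kw$ on $Q(z,27R)$. With $k=R+1-i-j$, the coefficient of $U_1^iU_2^j$ in $3^{-R}(1-U_1)(1+U_1+U_2)^R$ is
$$\frac{3(k-i)}{R+1}\cdot\frac{(R+1)!}{i!\,j!\,k!}\,3^{-R-1}.$$
Under this trinomial law, $k-i$ has mean $0$ and variance $2(R+1)/3$. So the absolute values of the coefficients add up to at most $(6/R)^{1/2}$. The same holds with $1-U_2$ in place of $1-U_1$.

The operator $K$ only involves points at distance at most $2$. Therefore, for $i_1,\dots,i_9\in\{1,2\}$, we have on $Q(z,4R)$
$$\Big|\prod_{l=1}^9(1-U_{i_l})\,w\Big|=\Big|\prod_{l=1}^9\big((1-U_{i_l})K^R\big)\,w\Big|\le(6/R)^{9/2}\,n<1.$$
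The left side is an integer, so it vanishes. In other words, all differences of order nine and step $3$ of $(-1)^{a+b}w$ vanish there.

Hence $w$ agrees on $Q(z,3R)$ with a function $\phi$ that is a polynomial of degree at most $8$ on each coset of $6\ZZ^2$. Newton's interpolation formula, based at points near $z$, shows that $\phi$ is integer valued on $\ZZ^2$ and has coefficients $O(n^9)$. The function $(1-S_1-S_2)\phi$ is also a polynomial of degree at most $8$ on each coset. It vanishes on $Q(z,2R)$, and so everywhere. Thus $\phi\in\Q_8$.

Write $\phi=\phi_0+\Lambda\phi_1$ as in Lemma \ref{lem:poly}. Since $\phi_0$ and $\phi_1$ are fixed linear functions of $\phi$, both are $O(n^{16})$ on $Q(z,3R)$.

\smallskip\noindent{\it 2. The periodic part vanishes.}
On $Q(z,3R)$ we have $D\phi_0=-\Lambda(D\nu+D\phi_1)$. By the form of $\Lambda$, the integer $D\phi_0(a,b)$ is divisible by $\gcd(a,b)$ there. Let $\ell$ be a prime with $5\le\ell\le R$. By the Chinese remainder theorem, every coset of $6\ZZ^2$ meets $\ell\ZZ^2\cap Q(z,3R)$. As $\phi_0$ is constant on these cosets, $\ell$ divides every value of $D\phi_0$. By Chebyshev's estimate, the product of these primes is at least $e^{cR}$ for some absolute $c>0$. This exceeds $|D\phi_0|$ for large $n$, so $\phi_0=0$.

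\smallskip\noindent{\it 3. Conclusion.}
Now $\psi=\eta-\phi_1$ satisfies both Pascal's rule and $\Lambda\psi=0$ on $Q(z,3R)$. These equations give
$$\psi(a-1,b)=\frac a{a+b}\,\psi(a,b),\qquad\psi(a,b-1)=\frac b{a+b}\,\psi(a,b).$$
The same relations hold for $C$. So $\psi=\gamma C$ on $Q(z,3R)$ for some real $\gamma$. Since $C(a+1,b+1)\ge2C(a,b)$, for $y\in Q(z,R)$ we get
$$|\psi(y)|\le2^{-R}|\psi(y+(R,R))|=O(2^{-R}n^{16}).$$
For large $n$ it follows that $|\phi_1|\le|\eta|+|\psi|<1/D$ on $Q(z,R)$, so $\phi_1=0$ there. Thus $\eta=\gamma C$ on $Q(z,R)$, and $\beta=\alpha-\gamma$ has the required properties.
\end{proof}

\subsubsection{A row with many bad vertices}
Call a vertex $y$ \emph{exposed} if $|y|\ge n/3$ and at least $H$ of the points $y+(i,-i)$, $|i|<11H$, are bad vertices.

\begin{lemma}\label{lem:barrier}
If $n$ is large enough, every path from $(0,0)$ to a clear vertex contains an exposed vertex.
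\end{lemma}

\begin{proof}
Let $z=(a_0,b_0)$ be clear and take $\beta$ from Lemma \ref{lem:rigid}. For $0\le N\le|z|$ put
$$I_N=\{(a,N-a);\ N-b_0\le a\le a_0\}.$$
Every path to $z$ meets each $I_N$. On these sets $0\le C\le C(z)$, so
\begin{equation}\label{eq:close}
|\alpha C-\beta C|\le\varepsilon\quad\text{on }I_N .
\end{equation}
In particular, $\beta C$ is not an integer at a bad vertex of $I_N$. The set $I_{\max(a_0,b_0)}$ contains such a vertex, on an axis. Let $N$ be the largest level such that $\beta C$ is not integer valued on $I_N$. Then $n/2\le N<|z|-R$.

For $-1\le j\le5$ and $N-j-b_0\le a\le a_0$, put $g_j(a)=(-1)^a\beta\binom{N-j}{a}$. Pascal's rule gives $g_{j-1}(a)=g_j(a)-g_j(a-1)$. Since $g_{-1}$ is integer valued, $g_0$ is congruent modulo $1$ to a constant $t$. By the choice of $N$, $t\notin\ZZ$. The identity $(N+1)\binom N{a_0-1}=a_0\binom{N+1}{a_0}$ shows that $(N+1)t\in\ZZ$. Hence $\vvert t\vvert\ge1/(2n)$.

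Let $s$ be the least positive integer with $s^5\vvert t\vvert\ge2^{-6}$. Then $s\le H$. By minimality $s^5\vvert t\vvert\le1/2$, so $\vvert s^5t\vvert\ge2^{-6}$. The fifth difference of $g_5$ with step $1$ is congruent to $t$. Its fifth difference with step $s$ is a sum of $s^5$ such differences, so
$$\sum_{l=0}^5(-1)^l\binom5l g_5(a-ls)\equiv s^5t\pmod 1$$
whenever the six arguments lie in the domain of $g_5$. At one of them $\vvert g_5\vvert\ge2^{-11}>2\varepsilon$. By \eqref{eq:close}, every progression of six points with step $(s,-s)$ in $I_{N-5}$ therefore contains a bad vertex.

Let $y\in I_{N-5}$ be the vertex of the given path at level $N-5\geq n/3$. For large $n$ we have $\#I_{N-5}>R\ge11H$. So $y$ lies in a segment of $11H$ consecutive points of $I_{N-5}$. This segment contains at least $6H$ such progressions, and each point belongs to at most six of them. It thus contains at least $H$ bad vertices, and $y$ is exposed.
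\end{proof}

\subsubsection{End of the proof of Theorem \ref{theo:pascal}}
Suppose that $\alpha\notin\ZZ$ and that $\vvert\alpha C(\tau_m)\vvert\to0$ almost surely. Let $\varrho_n$ be the probability that $\tau_m$ is bad for some $m\ge n/3$. Then $\varrho_n\to0$.

\smallskip\noindent{\it 1. The walk visits a clear vertex with probability tending to $1$.}
Let $n\le m\le2n-2R^2$, and condition on $\T_m$. Let $J$ be the set of vertices of level $m+R^2$ within distance $R$ of the point $\tau_m+R^2(p,q)$, for the supremum norm. By Chebyshev's inequality, $\tau_{m+R^2}\in J$ with probability at least $3/4$.

Either all vertices of $J$ are clear, or there is a bad vertex within distance $31R$ of $\tau_m+R^2(p,q)$. In the second case its level is $m+R^2+O(R)$. By the de Moivre-Laplace local limit theorem, the walk visits it with probability at least $\theta/R$, where $\theta>0$ depends only on $p$.

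In both cases, for large $n$, the walk visits a clear or a bad vertex at some level in $(m,m+2R^2]$ with conditional probability at least $\theta/R$. Using consecutive blocks of $2R^2$ levels, the probability of visiting no clear vertex is at most
$$\varrho_n+(1-\theta/R)^{\lfloor n/(2R^2)\rfloor}.$$
This tends to $0$, since $n/R^3\to\infty$.

\smallskip\noindent{\it 2. The walk visits an exposed vertex with probability tending to $0$.}
Let $m_0=\lceil n/3\rceil$ and $|i|<11H$. The binomial law of $\tau_{m_0}$ is unimodal, with maximum $O(n^{-1/2})$. So it is at total variation distance $O(H/\sqrt n)$ from the law of $\tau_{m_0}+(i,-i)$. The later steps are independent of $\tau_{m_0}$, so the same bound holds for the laws of $(\tau_m;m\ge m_0)$ and $(\tau_m+(i,-i);m\ge m_0)$. Hence the translated walk visits a bad vertex at a level $m\geq m_0$ with probability at most $\varrho_n+O(H/\sqrt n)$.

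If the original walk visits an exposed vertex, this event occurs for at least $H$ of the fewer than $22H$ values of $i$. By Markov's inequality, the probability of visiting an exposed vertex is at most $22\varrho_n+O(H/\sqrt n)$, which tends to $0$.

\smallskip
For large $n$ these two statements contradict Lemma \ref{lem:barrier}. Hence $\alpha\in\ZZ$. \qed

\end{document}
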